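# Roots in spherical Artin groups are unique up to conjugacy

Claude

*Autonomous unpublished manuscript*

**Abstract.** González-Meneses proved that two braids with equal $m$-th powers are conjugate. We prove this for every Artin group of spherical type. The Nielsen–Thurston classification is replaced by an action on a CAT(−1) space. To construct it we show that the completed universal cover of a finite Coxeter arrangement complement is CAT(0), as conjectured by Allcock.

## 1. Results

González-Meneses [GM] proved uniqueness of roots up to conjugacy in the Artin groups of type $A_n$. Lee and Lee [LL] extended it to types $B_n$, $\tilde A_n$ and $\tilde C_n$, and Garnier [Ga] to complex braid groups of rank two. Bessis [Be] proved it for elements with a central power in every irreducible spherical type. To my knowledge, the case of arbitrary elements was open in types $D_n$, $E_6$, $E_7$, $E_8$, $F_4$, $H_3$ and $H_4$. We settle all of these, and also allow diagram automorphisms.

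Let $W$ be a finite Coxeter group and $A$ its Artin group. Let $\hat A$ be the semidirect product of $A$ with the automorphism group of the Coxeter diagram.

**Theorem A.** *If $a,b\in\hat A$ lie in the same coset of $A$ and $a^m=b^m$ for some $m\ne0$, then $a$ and $b$ are conjugate by an element of $A$. If moreover $A$ is irreducible, $a$ has no central power, and $a$ normalizes no parabolic subgroup other than $1$ and $A$, then $a=b$.*

Let $V$ be the complexified reflection representation and $V^\circ$ the complement of the mirrors. Put $\mathbf P=\mathbf P(V)$ and $\mathbf P^\circ=V^\circ/\mathbb C^*$. For irreducible $W$ with Coxeter number $h$, Couwenberg, Heckman and Looijenga [CHL] constructed flat Kähler metrics $H_k$ on $V^\circ$ for $0\le k<1/h$, with $H_0$ Euclidean. For $k$ slightly larger than $1/h$ they obtained complex hyperbolic metrics on $\mathbf P^\circ$.

**Theorem B.** *For $0\le k<1/h$, the metric completion of the universal cover of $(V^\circ,H_k)$ is CAT(0).*

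**Theorem C.** *If $W$ is irreducible of rank at least 2 and $k$ is slightly larger than $1/h$, then the completed universal cover $Z$ of $\mathbf P^\circ$ is CAT(−1).*

The case $k=0$ of Theorem B gives Allcock's conjecture [Al, Conjecture 1.4]. It was known in rank two [PP1]. For the braid arrangement it is stated as a conjecture in the recent paper [PP2], which excludes geodesic loops.

The main new step is a sharp Hessian inequality (§3). It shows that Moser's flow [Mo] shrinks the unit sphere of $H_k$ monotonically as $k$ increases to $1/h$ (§4), in the spirit of Caffarelli's contraction theorem. Bowditch's theory of short loops [Bo] then gives Theorems B and C (§5). Sections 6–8 deduce Theorem A. As in [GM], the deduction is an induction that separates exterior from interior behaviour.

**Notation.** All roots in the root system $R$ have the same length, so $\operatorname{Aut}R$ contains every diagram automorphism. Roots are linear forms, with reflections $v\mapsto v-\alpha(v)\alpha^\vee$. A *flat* $L$ is an intersection of mirrors. The roots vanishing on it form a root system $R_L$ with group $W_L$, and $L^\circ$ is the set of points of $L$ lying in no smaller flat. Subscripts $u,\bar u$ denote complex derivatives along a constant vector $u$. For standard facts on CAT spaces see [BH].

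## 2. Dunkl metrics

In §§2–5, $W$ is irreducible. Put

$$\Gamma(u,v)=\sum_{\alpha>0}\frac{\alpha(u)\alpha(v)}{\alpha(x)}\alpha^\vee,\qquad \nabla^k_uv=\partial_uv-k\Gamma(u,v),\qquad \varepsilon=1-kh .$$

The Euler field $x$ satisfies $\nabla^k_ux=\varepsilon u$. We use the following facts from [CHL, §§2–3, especially Theorem 3.1].

> The connection $\nabla^k$ is flat and torsion free. In rank at least 2 it has a $W$-invariant parallel Hermitian form $H_k$ depending real-analytically on $k$. For $0\le k<1/h$ this form is positive definite and unique up to a scalar. For $k=1/h$ it is positive semidefinite with kernel $\mathbb Cx$.

By averaging we take $H_k$ invariant under $\operatorname{Aut}R$. In rank one, $H_k=|x|^{-4k}|dx|^2$.

For $k<1/h$ put $Q_k=H_k(x,x)/\varepsilon^2$. This is the squared distance to the origin, and $\partial\bar\partial Q_k=H_k$. In rank at least 2 also put $F_k=H_k(x,x)/\varepsilon$, which is analytic across $k=1/h$. Both functions are multiplied by $|\lambda|^{2\varepsilon}$ under $x\mapsto\lambda x$.

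A *model* is a product $\mathbb C^l\times\prod V_i$, where the $V_i$ are irreducible reflection representations with $kh_i<1$, together with the function

$$Q=|w|^2+\sum Q_{i,k}(y_i).$$

Its *rank* is $\sum\dim V_i$. We need the local product structure of [CHL] with analytic dependence on $k$, so we include a proof.

**Lemma 1.** *Let $W$ have rank at least 2. There is $k_1>1/h$ such that the following hold for $0\le k\le k_1$. Let $0\neq x_0\in L^\circ$, and let $V=L\oplus\bigoplus V_i$ be the decomposition given by the components of $R_L$.*

(a) *There is a $W_L$-equivariant holomorphic chart $\Psi_k=(w,(y_i))$ centred at $x_0$, analytic in $k$, in which*
$$F_k=\varepsilon^{-1}B_k(x_0+\varepsilon w,x_0+\varepsilon w)+\varepsilon\sum c_i(k)Q_{i,k}(y_i).$$
*Here $B_k$ is a Hermitian form on $L$ and $c_i>0$. In particular, for $k<1/h$ the pair $(V,Q_k)$ is isomorphic near $x_0$ to an open subset of a model of smaller rank.*

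(b) *$F_k(x)$ is continuous and positive on $(V\setminus0)\times[0,k_1]$, and we may normalize so that $F_{1/h}=1$. Thus $\psi_k=\varepsilon^{-1}\log F_k$ is analytic in $k$.*

(c) *There is a $W_L$-equivariant holomorphic chart $\tau_k$ of $\mathbf P$, sending $[x_0]$ to the origin of a model, such that*
$$\psi_k=\log|f_k|^2+\varepsilon^{-1}\log(1+\varepsilon\,Q\circ\tau_k).$$
*Here $f_k$ is holomorphic, nonvanishing, $W_L$-invariant and homogeneous of degree one. Both $\tau_k$ and $f_k$ are analytic in $k$.*

*Proof.* We use induction on the rank, so the $Q_{i,k}$ are continuous. Proper parabolic subgroups have $h_i<h$, so we may assume that always $k_1h_i<1$.

Put $y=x-x_0$. Let $\nabla'$ be the connection defined using only $R_L$. Let $D$ be the operator equal to $0$ on $L$ and to $h_i$ on $V_i$. Then $\nabla^k_y=\partial_y-kD-kM(y)$, where $M$ is holomorphic and $M(0)=0$. The eigenvalues of $kD$ and $k\operatorname{ad}D$ lie in $(-1,1)$. Hence

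$$\partial_yG-k[D,G]=kMG,\qquad G(0)=1$$

has a unique power series solution. It converges by majorants, is analytic in $k$, and is equivariant.

Write $G^{-1}\nabla^kG=d-\sum_{j\ge0}\Omega_j$, where the 1-form $\Omega_j$ is homogeneous of degree $j$. Contracting the flatness equation with $y$ gives $j\Omega_j=k[D,\Omega_j]$. So $\Omega_j=0$ for $j\geq1$, and $G^{-1}\nabla^kG=\nabla'$.

The field $v=G^{-1}x-x_0$ satisfies $\nabla'_uv=\varepsilon G^{-1}u$. Taking $u=y$ and comparing homogeneous parts shows that

$$\Theta=G(1-kD)v/\varepsilon=y+O(|y|^2)$$

is analytic also at $\varepsilon=0$. Since $\nabla^k\Theta=G(1-kD)G^{-1}$ is parallel, the flow $\phi_t$ of $\Theta$ preserves $\nabla^k$. Let $\Psi_k=\lim_{t\to\infty}e^t(\phi_{-t}-x_0)$ be its Poincaré linearization. It is equivariant and analytic in $k$. It carries $\nabla^k$ to the limit of its rescalings at $x_0$, which is $\nabla'$.

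In this chart, the loop rotating $y_i$ has holonomy $e^{2\pi ikh_i}$ on $V_i$ and $1$ on the other summands. So the summands are orthogonal for $k>0$, and by continuity for $k=0$. By uniqueness, $H_k=B_k\oplus\bigoplus c_iH_{i,k}$. The Euler field differs from $\varepsilon\big(w+\sum y_i/(1-kh_i)\big)$ by a holomorphic $\nabla'$-parallel field. Such a field is constant, so this one equals $x_0$. This gives the formula in (a).

At $\varepsilon=0$ the vector $x_0$ spans the kernel of $B_k$. Hence $\ell_k=B_k(\cdot,x_0)/\varepsilon$ is analytic, and

$$F_k=\ell_k(x_0)+\varepsilon\Big(2\operatorname{Re}\ell_k(w)+B_k(w,w)+\sum c_iQ_{i,k}\Big).$$

So $F$ is continuous and $F_{1/h}$ is a nonnegative constant. If this constant were zero, then $F_k/\varepsilon$ would converge to a continuous plurisubharmonic function on the compact space $\mathbf P$ with Levi form $H_{1/h}\ne0$, which is impossible. Now (b) follows by compactness, after decreasing $k_1$.

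We may also assume that $H_k$ has at least $\dim V-1$ positive directions for $k\le k_1$. Then it is positive definite on $\ker\ell_k\oplus\bigoplus V_i$. Indeed, for $k=1/h$ this subspace is complementary to the kernel, and for $k>1/h$ it is the orthogonal complement of the negative vector $x_0$. In particular $c_i>0$. The slice $\ell_k(w)=0$ is transverse to the Euler field. Using it as a chart of $\mathbf P$ and changing coordinates linearly gives (c). ∎

Thus $g_k=\partial\bar\partial\psi_k$ is a Kähler metric on $\mathbf P^\circ$, with completion $\mathbf P$.

The fundamental group of the local mirror complement at $x_0$ injects into $\pi_1V^\circ$, as one sees by forgetting the mirrors that miss $x_0$. So the charts of Lemma 1 also describe the completed universal covers locally.

**Lemma 2.** *For $x$ bounded and $k$ in a compact subset of $[0,1/h)$, there are weights $c_\alpha(x,k)\ge1$ such that $H_k(u,u)\asymp\sum c_\alpha|\alpha(u)|^2$, with uniform constants.*

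*Proof.* Rank one is clear. By homogeneity and compactness it suffices to work near a unit vector $x_0$. Put $v=d\Psi_k(u)$. By induction,

$$H_k(u,u)\asymp|v|^2+\sum_{\alpha\in R_L}c_\alpha|\alpha(v)|^2.$$

By equivariance, $\alpha\circ\Psi_k$ is $\alpha$ times a unit. So $\alpha(v)$ is a unit times $\alpha(u)$, up to an error $O(|\alpha(\Psi_kx)|\,|u|)$. The sum $\sum c_\alpha|\alpha(\Psi_kx)|^2\asymp\sum Q_{i,k}$ is bounded, so we may replace $v$ by $u$. Finally, $|u|^2\asymp\sum_{\alpha\in R}|\alpha(u)|^2$. ∎

## 3. The Hessian inequality

**Proposition 3.** *For $0\le k<1/h$, the function $Q=Q_k$ satisfies*
$$|Q_{uu}|\le\frac{kh}{1-kh}\,Q_{u\bar u}\qquad\text{on }V^\circ .$$

*Proof.* The cases $k=0$ and rank one are immediate. Otherwise put $\kappa=kh$, so that $0<2k<\kappa<1$. By continuity we may assume that $u\in V^\circ$ and that the line $x+tu$ meets the mirrors at distinct points $t_\alpha$.

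Restrict everything to this line and put $\varphi(t)=Q_{t\bar t}=H_k(u,u)$. Near $t_\alpha$, Lemma 1(a) gives $Q=q_1+q_2|t-t_\alpha|^{2-4k}$ with $q_1,q_2$ smooth, and

$$|v|^2\lesssim H_k(v,v)\lesssim|t-t_\alpha|^{-4k}|v|^2 .$$

Near infinity, homogeneity gives $H_k(v,v)\asymp|t|^{-2\kappa}|v|^2$ and $Q_{tt}=O(|t|^{-2\kappa})$.

*Step 1. For every $s\notin\{t_\alpha\}$,*

$$\mathrm{p.v.}\int_{\mathbb C}\big(\varphi(t)-\varphi(s)\big)|t-s|^{2\kappa-4}\,dA(t)\le0.\tag{1}$$

This is a Hodge–Riemann inequality of the kind familiar from middle convolution. We prove it directly, taking $s=0$.

On $U=\mathbb C\setminus\{0,t_\alpha\}$, give the trivial bundle $V$ the metric $|t|^{2\kappa}H_k$ and the compatible flat connection $\tilde\nabla=\nabla^k+\kappa\,dt/t$. For a smooth square-integrable $V$-valued 1-form $\omega$, put

$$q(\omega)=\|\omega^{1,0}\|^2-\|\omega^{0,1}\|^2 .$$

There is no nonzero square-integrable holomorphic form $v(t)\,dt$ on $U$. Indeed, by the estimates above, $v$ would extend across each $t_\alpha$, have at most a simple pole at $0$, and be $O(t^{-2})$ at infinity. By Weyl's lemma, the forms $\tilde\nabla^{1,0}\eta$ with $\eta\in C_c^\infty(U,V)$ are therefore dense among square-integrable $(1,0)$-forms. If $\omega$ is closed, Stokes' theorem gives

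$$q(\omega)=q(\omega-\tilde\nabla\eta)\le\|\omega^{1,0}-\tilde\nabla^{1,0}\eta\|^2 .$$

Hence $q(\omega)\le0$ for every closed $\omega$.

In a multivalued $\tilde\nabla$-parallel unitary frame near $0$, the constant section $u$ has coordinates $\sum_{j\ge0}a_jt^{\kappa+j}$, with $|a_0|^2=\varphi(0)$. So the closed form $u\,t^{-2}dt$ has the local primitive

$$\sigma=\sum_j \frac{a_j\,t^{\kappa+j-1}}{\kappa+j-1},$$

which is single-valued as a section of $V$. Let $\chi$ be a cutoff equal to $1$ near $0$ and supported in $|t|<\rho$. Applying Stokes' theorem in this disc gives

$$0\ge q\big(ut^{-2}dt-\tilde\nabla(\chi\sigma)\big)=\int_{|t|>\rho}\varphi\,|t|^{2\kappa-4}dA+\pi\sum_j\frac{|a_j|^2\rho^{2(\kappa+j-1)}}{\kappa+j-1}.$$

The term $j=0$ equals $-\varphi(0)\int_{|t|>\rho}|t|^{2\kappa-4}dA$. The remaining sum tends to zero with $\rho$. This proves (1).

*Step 2. The function $\varphi$ is a Riesz potential.* Inequality (1) says that the distribution $(-\Delta)^{1-\kappa}\varphi$ is nonnegative away from the $t_\alpha$. Let $f$ be a test function and $\chi_r$ a cutoff at scale $r$ around $t_\alpha$. Then

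$$|(-\Delta)^{1-\kappa}(f\chi_r)|\lesssim r^{2\kappa-2}\big(1+|t-t_\alpha|/r\big)^{2\kappa-4}.$$

The integral of this against $\varphi$ is $O(r^{2\kappa-4k})$, which tends to zero. So the distribution is nonnegative on all of $\mathbb C$.

By the Riesz decomposition theorem [La, Ch. I, §6], a nonnegative function with this property is a Riesz potential plus a nonnegative constant. Since $\varphi\to0$ at infinity, there is a positive measure $\mu$ with

$$\varphi(t)=\int|t-s|^{-2\kappa}\,d\mu(s)\quad\text{almost everywhere.}$$

*Step 3.* Put

$$\beta(t)=Q_{tt}+\frac\kappa\varepsilon\int\frac{\overline{t-s}}{t-s}\,|t-s|^{-2\kappa}\,d\mu(s).$$

We have $\partial\bar\partial|t|^{2\varepsilon}=\varepsilon^2|t|^{-2\kappa}$ and $\partial^2|t|^{2\varepsilon}=-\varepsilon\kappa(\bar t/t)|t|^{-2\kappa}$. Therefore $\bar\partial\beta=\partial\varphi-\partial\varphi=0$ as distributions, and $\beta$ is entire. Since $|\beta|\le|Q_{tt}|+(\kappa/\varepsilon)\varphi$ tends to zero at infinity, $\beta=0$. Hence $|Q_{tt}|\le(\kappa/\varepsilon)\varphi$. ∎

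## 4. A contracting flow

Let $W$ have rank at least 2 and let $0\le k<1/h$. Identify the unit sphere $\{Q_k=1\}\cap V^\circ$ with $S=V^\circ/\mathbb R_{>0}$. Since $H_k=F_k(g_k+\varepsilon|\partial\psi_k|^2)$, its metric is

$$G_k=\varepsilon g_k+\varepsilon^2\theta_k^2,\qquad\theta_k=\operatorname{Im}\partial\psi_k .$$

**Proposition 4.** *There is an isotopy $\Phi_k$ of $S$ such that the metrics $G_k'=\Phi_k^*G_k$ satisfy:*

1. *$G'_k$ is nonincreasing in $k$;*
2. *on each compact subinterval of $[0,1/h)$ there is $C$ with $G'_k\le e^{C|k-k'|}G'_{k'}$;*
3. *$G'_k\le C(1-kh)\,G'_0$ for a constant $C$.*

*Proof.* Dots denote $k$-derivatives. Since $\psi_k(\lambda x)=\psi_k(x)+\log|\lambda|^2$, the function $\dot\psi$ descends to $\mathbf P^\circ$. Define the Moser vector field $\xi_k$ by $g_k(v,\xi_k)=-\frac12\partial\dot\psi(v)$. Let $T$ be the $(2,0)$-part of the $g_k$-Hessian of $\dot\psi$. Differentiating the definition of $\xi$, and using $d\theta=i\partial\bar\partial\psi$, gives

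$$(\dot g+\mathcal L_\xi g)(u,u)=-\operatorname{Re}T(u,u),\qquad \dot\theta+\iota_\xi d\theta=0.\tag{2}$$

*Step 1: a sharp bound for $T$.* Represent tangent vectors to $\mathbf P^\circ$ by *horizontal* vectors $u\in V$, meaning $\psi_u=0$. In flat coordinates for $\nabla^k$, the metric $\varepsilon g_k$ is the Fubini–Study metric, and the horizontal affine hyperplane gives normal coordinates. Hence

$$T(u,u)=\dot\psi_{uu}+k\,\partial\dot\psi(\Gamma(u,u)).$$

The function $F_k$ is a Hermitian form in flat coordinates, so its $(2,0)$-Hessian for $\nabla^k$ vanishes. That is,

$$\psi_{uu}+\varepsilon\psi_u^2+k\,\partial\psi(\Gamma(u,u))=0$$

for all $x,u,k$. Differentiate in $k$ and then take $u$ horizontal. This gives

$$T(u,u)=-\partial\psi(\Gamma(u,u))=\psi_{uu}/k .$$

For horizontal $u$ we have $\psi_{uu}/\psi_{u\bar u}=Q_{uu}/Q_{u\bar u}$. So Proposition 3 yields

$$|T(u,u)|\le\frac h\varepsilon\,g_k(u,u),\tag{3}$$

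which holds also at $k=0$ by continuity.

*Step 2: a bound that is uniform as $k\to1/h$.* We claim that

$$|T(u,u)|\le Cg_k(u,u)\qquad(0\le k<1/h).\tag{4}$$

By (3) and compactness, it suffices to bound $\psi_{uu}$ for horizontal $u$ in a chart of Lemma 1(c). Let $v=d\tau(u)$, and let $Q$ and $\|\cdot\|$ be the potential and the flat norm of the model. Then

$$g_k(u,u)\asymp\|v\|^2,\qquad |v|\lesssim\|v\|,\qquad |Q_v|\le\sqrt Q\,\|v\|.$$

Horizontality gives $|df(u)|\lesssim\|v\|$, and hence $|u|\lesssim\|v\|$. By the chain rule,

$$|\psi_{uu}|\lesssim|u|^2+|Q_v|^2+|Q_{vv}|+\|\tau_{uu}\| .$$

Proposition 3 for the factors $V_i$ gives $|Q_{vv}|\lesssim\|v\|^2$, uniformly because $kh_i\le h_i/h<1$. For $\alpha\in R_L$, the function $\alpha\circ\tau$ is $\alpha$ times a unit, so

$$|\alpha(\tau_{uu})|\lesssim|\alpha(v)|\,|u|+|\alpha(\tau x)|\,|u|^2.$$

Lemma 2 now gives $\|\tau_{uu}\|\lesssim\|v\|\,|u|+|u|^2\lesssim\|v\|^2$. This proves (4).

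*Step 3: a mirror point $p'$ nearest to a given $p\in\mathbf P^\circ$ lies on only one mirror.* In the chart centred at $p'$, a shortest path from $p$ ends along a ray, and $g_k$ is asymptotic to the flat metric. So it suffices to show that, in a model of rank at least 2, every regular point is strictly closer to the mirrors than to the origin.

If $w\ne0$ or there are several factors, shrink $y_1$ alone. Otherwise we are in a single $V_1$ of dimension at least 2. Suppose the assertion fails at a point with flat coordinate vector $e$. Then the inverse of the flat coordinates extends to the ball $B(e,|e|)$. By dilation it extends to a holomorphic immersion $j$ of the half-space $\operatorname{Re}\langle\cdot,e\rangle>0$ into $V_1^\circ$, with $Q_1(j(e'))=|e'|^2$.

On the affine space $e+e^\perp$, each $\alpha\circ j$ is entire and has no zeros. It has polynomial growth, because $Q_1(y)\asymp|y|^{2-2kh_1}$. So each $\alpha\circ j$ is constant there, a contradiction.

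*Step 4: the flow of $\xi$ is complete.* Near a point lying on exactly one mirror, choose coordinates $(w,y)$, independent of $k$, in which the reflection is $y\mapsto-y$. By Lemma 1(c), a local potential is a real-analytic function of $k$, $w$, $y^2$ and $|y|^{2-4k}$. Hence

$$g_{y\bar y}\asymp|y|^{-4k},\quad g_{w\bar y}=O(|y|^{1-4k}),\quad \dot\psi_w=O(1),\quad \dot\psi_y=O\big(|y|^{1-4k}\big|\log|y|\big|\big).$$

It follows that $\xi^w=O(1)$ and $\xi^y=O(|y|\,|\log|y||)$. So nearby regular points flow for a uniform time in both directions without reaching the mirror, and points with $y\to0$ are carried to points with $y\to0$.

Let $p(k)$ be a trajectory, and let $\delta(k)$ be its $g_k$-distance to the mirrors. By Step 3 and the last paragraph, a shortest path from $p(k)$ to the mirrors can be flowed for a short time, and it still ends on a mirror. By (2) and (4),

$$\delta(k')\le e^{C|k'-k|}\delta(k)\quad\text{for }k'\text{ near }k.$$

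The function $\delta$ is also lower semicontinuous, since closed balls about $p(k)$ of radius less than $\delta(k)$ are compact in $\mathbf P^\circ$. So $\log\delta$ is continuous, and the displayed inequality makes it $C$-Lipschitz. By Lemma 1(c), the distance to the mirrors tends to zero at the mirrors, uniformly in $k$. Hence trajectories stay in compact subsets of $\mathbf P^\circ$.

*Step 5.* Let $\Phi_k$ be the flow of the $\theta_k$-horizontal lift of $\xi_k$ to $S$. By (2), $\Phi_k^*\theta_k=\theta_0$. By (2) and (3),

$$\frac d{dk}\Phi_k^*(\varepsilon g_k)=\Phi_k^*\big(-hg_k-\varepsilon\operatorname{Re}T\big)\le0 .$$

This proves assertion 1. Assertions 2 and 3 follow from (2) and (4). ∎

## 5. Curvature bounds

We use two theorems from [AKP, Ch. 9] about a complete, locally CAT(1) length space $\Sigma$. Neither assumes local compactness.

* **Globalization.** If every loop of length $<2\pi$ contracts through loops of length $<2\pi$, then $\Sigma$ is CAT(1).
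* **Lifting globalization.** For each $p\in\Sigma$ there is a pointed complete CAT(1) length space with a pointed, locally distance-preserving map to $(\Sigma,p)$, through which paths from $p$ of length $<\pi/2$ lift uniquely.

For compact spaces the next lemma is due to Bowditch [Bo].

**Lemma 5.** *If a loop in $\Sigma$ contracts through loops of length at most $\ell'<2\pi$, then it contracts through loops no longer than itself.*

*Proof.* Call a loop $\gamma$ *good* if there is a continuous family of paths of length $<\pi/2$ from one point to the points $\gamma(t)$, $t\in S^1$. Lifting this family lifts $\gamma$ to a closed loop of the same length in a CAT(1) space.

If this length is at most $\ell'$, the lift lies in a ball of radius $\ell'/4<\pi/2$. As centre one can take the midpoint of two points bisecting the loop. Radial contraction of this ball does not increase lengths, so $\gamma$ has the required contraction.

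The radial paths have length at most $\ell'/4$. Appending short geodesics to their images shows that all loops sufficiently close to $\gamma$ are good. The required closeness is uniform over the compact image of a homotopy. So goodness propagates from the constant loop along the given homotopy. ∎

**Proof of Theorem B.** The space in question is the Euclidean cone over the completed universal cover $\Sigma_k$ of $(S,G_k)$. By Berestovskii's theorem [BH, II.3.14], it is CAT(0) if and only if $\Sigma_k$ is CAT(1). In rank one, $\Sigma_k=\mathbb R$.

In higher rank, Lemma 1(a) and induction show that $\Sigma_k$ is locally isometric to the unit sphere of a CAT(0) cone. So it is locally CAT(1) for every $k\in[0,1/h)$. It is simply connected, because loops can be approximated by loops in its regular part. By Proposition 4, we may regard the $\Sigma_k$ as one space with a nonincreasing family of bi-Lipschitz equivalent metrics.

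Let $\gamma$ be a loop of length $\ell\in(0,2\pi)$ in $\Sigma_k$. Using geodesic polygons, contract it through loops of bounded length. By Proposition 4(3), all these loops have length at most $\ell$ in $\Sigma_{k'}$ for some $k'<1/h$.

Choose $\lambda>1$ with $\lambda\ell<2\pi$. Subdivide $[k,k']$ so that consecutive metrics are $\lambda$-bi-Lipschitz. The loop $\gamma$ has length at most $\ell$ in all of them. Suppose it contracts through loops of length at most $\ell$ in one of these metrics. In the preceding metric it then contracts through loops of length at most $\lambda\ell$, and hence, by Lemma 5, through loops of length at most $\ell$. After finitely many steps this holds in $\Sigma_k$. Globalization finishes the proof. ∎

For Theorem C we use Allcock's extension theorem [Al, Theorem 1.1].

> Let $\Lambda$ be a nonempty closed convex subset of a complete geodesic space. Suppose that:
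> (i) geodesic triangles with a vertex in $\Lambda$ satisfy CAT(−1);
> (ii) local geodesics in the completed tangent cones at points of $\Lambda$ are unique;
> (iii) for some $\lambda>0$, each closed ball $\bar B(x,\lambda\,d(x,\Lambda))$ with $x\notin\Lambda$ is complete and CAT(−1).
> Then the space is CAT(−1).

**Lemma 6.** *Let $Y$ be the completed universal cover of the regular part of a model. Then $\mathcal B=\{Q<1\}\subset Y$, with the metric $-\partial\bar\partial\log(1-Q)$, is CAT(−1).*

*Proof.* We use induction on the rank. In rank zero, $\mathcal B$ is complex hyperbolic space, with curvature in $[-4,-1]$. In general, put $\tanh r=\sqrt Q$. The metric becomes

$$dr^2+\sinh^2r\;G^{(r)},\qquad G^{(r)}=G+\sinh^2r\;\eta^2,$$

where $G$ and $\eta$ are the metric and the contact form of the unit sphere of $Y$. So $\mathcal B$ is complete, and geodesics from the origin are radial.

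Let $\Lambda=\mathcal B\cap\mathbb C^l$. The automorphisms of the unit ball $\Lambda$ extend to isometries of $\mathcal B$ by the usual formula, which multiplies the remaining flat coordinates by a nonvanishing function of $w$. So every point of $\Lambda$ is equivalent to the origin, and $\Lambda$ is convex. Combined with Lemma 1(a), this shows that each point of $\mathcal B$ has a *radial* neighbourhood, that is, one isometric to a ball about the origin of a space of the same kind.

*Geodesics exist.* Take a minimizing sequence of paths between two points. Their projections to the model, which is a proper space for this metric, subconverge to a path $\bar\gamma$. Subdivide $\bar\gamma$ so that each piece lies in a radial ball centred at one of its endpoints. A late member of the sequence passes close to lifts of the subdivision points. Consecutive lifts are joined by radial segments no longer than the corresponding pieces of $\bar\gamma$. Together these segments form a shortest path.

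*Condition (i).* Take the vertex at the origin. We may assume that the opposite side $(r(t),\xi(t))$ misses the origin. Define $\vartheta(t)$ by letting $\vartheta'(t)$ be the speed of $\xi$ in $G^{(r(t))}$. In a hyperbolic sector with polar coordinates $(r,\vartheta)$, let

$$D=\{(r,\vartheta(t)):0\le r\le r(t)\}.$$

Since $G^{(r)}$ increases with $r$, the map $(r,\vartheta(t))\mapsto(r,\xi(t))$ from $D$ to $\mathcal B$ does not increase lengths. It preserves the lengths of the three sides, which are therefore geodesics of $D$. A closed, contractible, rectifiably connected subset of a finite CAT(−1) hyperbolic 2-complex is CAT(−1) in its path metric [Ri]. This applies to $D$, and (i) follows.

*Condition (ii).* The tangent cone is $Y$, which is CAT(0) by Theorem B.

*Condition (iii), on bounded sets.* We may assume that $x$ has $w=0$. The unit sphere of $\prod V_i$ is compact. By Lemma 1(a) and scaling, there is therefore $\delta>0$ such that the flat ball of radius $\delta\sqrt{Q(x)}$ about $x$ is isomorphic, preserving $Q$, to a ball in the completed cover of a model of smaller rank. The flat and hyperbolic metrics are comparable on bounded subsets of $\mathcal B$, so induction gives (iii) there.

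By (i), closed balls about the origin are convex. Allcock's theorem applies to each of them, and they exhaust $\mathcal B$. ∎

**Proof of Theorem C.** Take $1/h<k\le k_1$ and the metric $|\varepsilon|g_k$. By Lemmas 1(c) and 6, $Z$ is locally CAT(−1). It is complete, and it is simply connected for the same reason as $\Sigma_k$. The Cartan–Hadamard theorem applies. ∎

## 6. Fixed points and parabolic subgroups

Now let $W$ be any finite Coxeter group, and let $X$ be the Euclidean completion of the universal cover of $V^\circ$. The groups $A$ and $\hat A$ consist of all lifts to $X$ of $W$ and $\operatorname{Aut}R$ respectively. The stabilizers in $A$ of points of $X$ are exactly the parabolic subgroups.

Intersections of parabolic subgroups are parabolic [CGGW]. So each $g\in A$ lies in a smallest parabolic subgroup $P(g)$. It can be computed inside any parabolic subgroup containing $g$ [Go].

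Scalar multiplication lifts to an action $\lambda\mapsto\mathbf e^\lambda$ of $\mathbb C$ on $X$ that commutes with $\hat A$. The full twist $z=\mathbf e^{2\pi i}$ belongs to $A$.

Let $P$ be the stabilizer of a point over $L^\circ$, and let $X_L$ be the space associated with $R_L$. The projection $V\to L^\perp$ lifts to a map $X\to X_L$. This map is equivariant for a homomorphism

$$\operatorname{res}:\{a\in\hat A:\text{the image of }a\text{ in }\operatorname{Aut}R\text{ preserves }L\}\longrightarrow\hat P,$$

which is the identity on $P$. Its domain contains the normalizer of $P$. Near the given point, $X$ is identified with an open subset of $L\times X_L$.

**Lemma 7.** *Assume the conjugacy statement of Theorem A for $P$. If $a,b\in\hat A$ normalize $P$, $aP=bP$ and $a^m=b^m$, then $a$ and $b$ are conjugate by an element of $P$.*

*Proof.* Choose $p\in P$ with $\operatorname{res}(pap^{-1})=\operatorname{res}(b)$. Both $pap^{-1}$ and $b$ lie in $bP$, on which $\operatorname{res}$ is injective. ∎

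Suppose that $W$ is irreducible of rank at least 2. The local charts show that $X\setminus0\to Z$ is a principal $\mathbb C$-bundle. The group $\hat A$ acts on $Z$ cocompactly, by isometries, with discrete orbits. Hence there is $\delta>0$ such that any element moving some point by less than $\delta$ fixes a point. By Theorem C, each element is therefore either *elliptic* (it fixes a point) or *loxodromic* (it translates a unique axis). Nonzero powers have the same type.

An elliptic element $c$ acts on the fibre over a fixed point as $\mathbf e^{\rho(c)}$, where

$$\rho(c)\in\frac{2\pi i}{|\operatorname{Aut}R|}\,\mathbb Z .$$

The fixed set is connected, so $\rho(c)$ does not depend on the fixed point. The function $\rho$ is invariant under conjugation and additive on point stabilizers.

**Lemma 8.** *If $a,b\in\hat A$ are loxodromic and $a^m=b^m$, then they have the same axis, and $c=b^{-1}a$ fixes pointwise its preimage in $X$.*

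*Proof.* Both translate the axis of $a^m$ by the same amount, so $c$ fixes it pointwise. The equation $(bc)^m=b^m$ says that a product of $|m|$ conjugates of $c$ by powers of $b$ is trivial. Hence $\rho(c)=0$. ∎

**Lemma 9.** *Let $W$ be arbitrary. Let $\gamma=a\,\mathbf e^\lambda$ with $a\in\hat A$, and suppose that $\gamma^m=g\in A$ for some $m\geq 1$. Then $\gamma$ fixes a point of $X$ whose stabilizer in $A$ is $P(g)$.*

*Proof.* We use induction on the rank. Rank one is clear. If $P(g)=A$, take the origin.

Suppose that $W$ is reducible. For each cycle of $s$ factors of $X$ permuted by $\gamma$, apply induction to $\gamma^s$ on one factor. Transport the resulting point to the other factors of the cycle by $\gamma$.

Otherwise $g$ is elliptic with $\rho(g)=0$. So $a$ fixes a point of $Z$. On the fibre over that point, $\gamma$ is a translation of finite order, so it fixes a point $\tilde x\neq0$. Near $\tilde x$, it acts on $L\times X_L$ as the product of a linear map and $\operatorname{res}(a)\mathbf e^\lambda$. Induction gives a fixed point in $X_L$ with stabilizer $P(g)$, and we scale it close to the origin of $X_L$. ∎

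The exceptional types require the following fact about triality.

**Lemma 10.** *Let $W$ have type $D_4$, and let $\sigma$ be a diagram automorphism of order 3. Suppose that $a\in A\sigma$, $b\in A\sigma^{-1}$ and $a^m=b^m=g$, where $m$ is a positive multiple of $|\operatorname{Aut}R|$. Then the $A$-conjugacy class of $g$ is invariant under all diagram automorphisms.*

*Proof.* The class is $\sigma$-invariant because $a$ commutes with $g$. We need a transposition that fixes an $A$-conjugate of $g$. Let $s_1,s_2,s_3$ be the leaves of the diagram and $s_0$ its centre.

Suppose that $g$ is elliptic. Then $g=g_0z^j$ with $P(g_0)$ proper. After conjugating, $P(g_0)$ is generated by a set $J$ of standard generators. If $J$ contains at most one leaf, a transposition fixes $g$.

The three pairs of leaves are pairwise nonconjugate in $W$, and so are the three subdiagrams of type $A_3$. Since $a$ normalizes $P(g_0)$, the only other possibility is $J=\{s_1,s_2,s_3\}$, with $a$ permuting $J$ cyclically. Then $g_0$ is a power of $s_1s_2s_3$, and every diagram automorphism fixes $g$.

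Suppose that $g$ is loxodromic. By Lemma 8, the element $c=b^{-1}a\in A\sigma^2$ fixes the preimage of the axis. So its image in $\operatorname{Aut}R$ has a fixed space of dimension at least 2. By Springer's theorem, recalled in §7, this space is $W$-conjugate to the plane $V^\sigma$. The line $\mathbf P(V^\sigma)$ meets the mirrors in a finite set, so $c$ fixes a regular point of $X$.

After conjugating by $A$, this point is also fixed by $\sigma$. Its stabilizer in $A$ is trivial, so $c=\sigma^2$. Hence $g$ commutes with $\sigma$. The fixed subgroup $A^\sigma$ is generated by $s_0$ and $s_1s_2s_3$ [Mi], so every diagram automorphism fixes $g$. ∎

## 7. Conjugacy in the Coxeter group

Let $L\ne0$ be a flat, and let $N$ be its stabilizer in $W$. A conjugacy class $\mathfrak c$ in the Artin group of $R_L$ consists of one class for each component of $R_L$. We call that class the *label* of the component.

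The stabilizer of $L$ in $\operatorname{Aut}R$ acts on such classes through diagram automorphisms. The map $-1$ on any component acts trivially, because the corresponding automorphism is conjugation by the Garside element.

**Proposition 11.** *Let $W$ be irreducible. Let $w,w'\in\operatorname{Aut}R$ lie in the same coset of $W$, preserve $L$ and $\mathfrak c$, and have eigenvectors in $L^\circ$ with the same eigenvalue $\zeta$. Assume:*

(T) *if $w,w'$ induce mutually inverse automorphisms of order 3 on the diagram of a component of type $D_4$, then the label of that component is invariant under all diagram automorphisms.*

*Then some $n\in N$ fixes $\mathfrak c$ and satisfies $nwn^{-1}=w'$ on $L$.*

*Proof.* Let $d$ be the order of $\zeta$. We may replace $(w,w',\zeta)$ by $(-w,-w',-\zeta)$. This removes the twisted cosets in types $A_n$ and $E_6$. If $\dim L=1$, take $n=1$.

**Type $A$.** The flat is given by a partition of the coordinates into blocks. Colour each block by its size and label. Every colour-preserving permutation of the blocks is induced by an element of $N$ fixing $\mathfrak c$.

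An eigenvector in $L^\circ$ has distinct block coordinates. So all cycles of $w$ have length $d$, except for at most one fixed block, and likewise for $w'$. Hence $w$ and $w'$ have the same cycle type on each colour.

**Types $B$ and $D$, for cosets of signed permutations.** In type $D_4$ this covers all cosets of order at most 2, after conjugating by triality.

The flat has a zero block of size $r\ge0$, with $r\neq1$ in type $D$. The other blocks have sizes $n_j$ and coordinates $y_j$. Colour the latter blocks as before, and let $M$ be the group of colour-preserving signed permutations of the $y_j$. Let $\chi:M\to\{\pm1\}$ be the product of the signs on the blocks of odd size.

In type $B$, every element of $M$ is induced by an element of $N$ fixing $\mathfrak c$. The same holds in type $D$ if $r\ge2$ and the class on the zero block is invariant under a sign change of one coordinate. In the remaining cases it holds for $\ker\chi$, and $\chi(w)=\chi(w')$ because $w$ and $w'$ lie in the same coset.

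Let $e$ be the order of $\zeta^2$. Every cycle of $w$ has length $e$ and sign $\zeta^e$, except possibly one 1-cycle on which the eigenvector vanishes. This exception requires type $D$, $r=0$ and $n_j=1$. If $e>1$, its presence is determined by the number of singleton blocks modulo $e$. In all cases its sign is determined by $\chi(w)$. So $w$ and $w'$ are conjugate in $M$.

If $\chi\ne1$, choose a cycle of $w$ consisting of blocks of odd size. If it is negative, the cycle itself centralizes $w$ and has $\chi=-1$. If it is positive, its length is odd, and $-1$ on its support has these two properties. So the conjugating element can be chosen in $\ker\chi$.

**The remaining cosets.** We use the following theorems of Springer [Sp, 3.4 and 6.2] and Lehrer–Springer [LS].

> The maximal $\zeta$-eigenspaces of elements of a given coset are $W$-conjugate. If $E$ is one of them, its stabilizer in $W$ induces a reflection group $W(\zeta)$ on $E$. The mirrors of $W(\zeta)$ are the intersections of $E$ with the mirrors of $W$ not containing $E$.

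Choose $E$ to contain the eigenvector of $w$. An element of the coset acting as $\zeta$ on $E$ agrees with $w$ modulo $W_L$, since their quotient fixes a point of $L^\circ$. Likewise, $w'$ is described by a flat $E\cap uL$ of $W(\zeta)$, for some $u\in W$. If this flat lies in the $W(\zeta)$-orbit of $E\cap L$, then $w$ and $w'$ are $N$-conjugate modulo $W_L$. For the same reason, elements of $W$ preserving $E$ and $E\cap L$ centralize $w$ modulo $W_L$.

This settles the case $L=V$, and hence rank two. If $E=V$, then $w=w'=\zeta$ on $L$ and there is nothing to prove.

The table lists the other cases with $\dim E\ge2$, up to the sign change above. It has one entry for each $W(\zeta)$-orbit of nonzero flats with $R_L\ne\emptyset$. Parentheses enclose a single $w$-orbit of components, and the other components are $w$-invariant. A left superscript on a $D$-component is the order of the induced diagram automorphism.

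| Coset | $d$ | $W(\zeta)$ | Types of $R_L$ |
|---|---|---|---|
| ${}^3D_4$ | 1 | $I_2(6)$ | $A_1$; $(A_1^3)$ |
| | 3 | $G_4$ | $A_2$ |
| $F_4$ | 3 | $G_5$ | $A_2$ (long); $A_2$ (short) |
| | 4 | $G_8$ | $B_2$ |
| ${}^2F_4$ | 1 | $I_2(8)$ | $(A_1^2)$; $B_2$ |
| | 4 | $G_{12}$ | $(A_1^2)$ |
| | 8 | $G_8$ | $B_2$ |
| $H_4$ | 3 | $G_{20}$ | $A_2$ |
| | 4 | $G_{22}$ | $(A_1^2)$ |
| | 5 | $G_{16}$ | $I_2(5)$ |
| $E_6$ | 2 | $F_4$ | $A_1$; $(A_1^2)$; $A_2$; $A_1(A_1^2)$; $A_3$; $(A_2^2)$; $A_2(A_1^2)$; ${}^2D_4$; $A_5$; $A_1(A_2^2)$ |
| | 3 | $G_{25}$ | $A_2$; $A_2A_2$; ${}^3D_4$ |
| | 4 | $G_8$ | $A_3$ |
| | 6 | $G_5$ | $A_2$; $(A_2^2)$ |
| $E_7$ | 3 | $G_{26}$ | $A_2$; $(A_1^3)$; ${}^3D_4$; $A_5$; $A_2(A_1^3)$ |
| | 4 | $G_8$ | $A_1A_1A_1$; ${}^2D_4A_1$ |
| $E_8$ | 3 | $G_{32}$ | $A_2$; $A_2A_2$; ${}^3D_4$; $E_6$; ${}^3D_4A_2$ |
| | 4 | $G_{31}$ | $(A_1^2)$; $(A_1^2)(A_1^2)$; $(A_2^2)$; $D_4$; $(A_1^2)(A_2^2)$; $(A_3^2)$; ${}^2D_6$ |
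| | 5 | $G_{16}$ | $A_4$ |
| | 8 | $G_9$ | ${}^2D_4$; $(A_1^4)$ |
| | 12 | $G_{10}$ | ${}^3D_4$; $(A_2^2)$ |

If $\dim E=1$ there is only one nonzero flat. Then $R_L$ is empty except in the following cases:

* in $E_6$, type $A_1$ for $d=5$;
* in $E_7$, types $A_2$, $A_1(A_1^2)$, $(A_1^3)$ for $d=5,8,12$ respectively;
* in $E_8$, types $A_1$, $A_2$ for $d=7,9$ respectively.

For Weyl groups these data are the standard classification of $d$-split Levi subgroups; see [BMM], and [OT, Appendix C] for the orbits of flats. They can be checked by counting, since each positive root not vanishing on $E$ cuts out exactly one mirror of $W(\zeta)$. For example, the groups in the $H_4$ rows have single orbits of $20$, $30$ and $12$ mirrors. These correspond to rank-two subsystems with $3$, $2$ and $5$ positive roots.

In each row the entries are pairwise nonconjugate in $W$. So some $n\in N$ conjugates $w$ to $w'$ modulo $W_L$. Both $\mathfrak c$ and $\mathfrak c'=n^{-1}\mathfrak c$ are $w$-invariant. It suffices to carry $\mathfrak c$ to $\mathfrak c'$ by an element of $N$ that centralizes $w$ modulo $W_L$. We postpone two cases with $d=4$: the type $A_1A_1A_1$ in $E_7$, and the type $D_4$ in $E_8$.

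*Components not of type $B_2$, $D_4$ or $D_6$.* Diagram automorphisms act trivially on their labels. For each type, $\mathfrak c$ and $\mathfrak c'$ have the same multiset of labels, and labels are constant on $w$-orbits. So $\mathfrak c$ and $\mathfrak c'$ agree on that type if it forms one orbit, or two orbits of sizes 1 and 2.

This leaves $A_2A_2$ and $(A_1^2)(A_1^2)$. Here the two orbits correspond to the end nodes of a parabolic subgroup $G_{25}$, respectively $S_4$, of $W(\zeta)$. That subgroup is a quotient of the four-strand braid group, and the image of the half twist exchanges the two orbits.

*Components of type $B_2$, $D_4$ or $D_6$.* There is at most one such component, and we show that $\mathfrak c$ and $\mathfrak c'$ agree on it.

* On $B_2$, the group $N$ acts trivially on the diagram, since its two nodes are not conjugate in $W(F_4)$.
* If $w$ induces an involution on $D_4$ or $D_6$, the stabilizers of both labels contain it. That involution generates a self-normalizing subgroup of the diagram automorphism group, of index 3 or 1. Since the labels lie in one orbit, they are equal.
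* If $w$ induces a triality, then either $n$ induces a power of it, or $w'$ induces its inverse. In the first case $n$ fixes the label. In the second case it does so by (T).

*The postponed cases.* Here $L$ is spanned by the roots orthogonal to $R_L$, which form a system $R'$ of type $D_4$. The group $W(R')$ is normal in $N$ and acts trivially on $L^\perp$. It contains an element whose square is $-1$ on $L$, and such an element has a $\zeta$-eigenvector in $L^\circ$. By the $N$-conjugacy already proved, $w$ and $w'$ agree on $L$ with $\zeta$-regular elements of $W(R')$. By Springer's theorem these are conjugate in $W(R')$, which fixes $\mathfrak c$. ∎

## 8. Proof of Theorem A

We may take $m>0$. We use induction on the rank, rank at most one being clear.

**Reducible $W$.** The elements $a,b$ permute the irreducible factors of $X$ in the same way. Consider a cycle $X_0,\dots,X_{s-1}$ of factors, with Artin groups $A^{(0)},\dots,A^{(s-1)}$. By induction, some $p_0\in A^{(0)}$ conjugates $a^s|_{X_0}$ to $b^s|_{X_0}$. On $X_i$ put $p_i=b^ip_0a^{-i}$. This lies in $A^{(i)}$, because $a$ and $b$ lie in the same coset. The product of the $p_i$ over all cycles conjugates $a$ to $b$.

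Now let $W$ be irreducible of rank at least 2, and put $g=a^m=b^m$.

**Loxodromic $g$.** Let $P$ be the intersection of the stabilizers in $A$ of the points of $X$ over the axis. It is a proper parabolic subgroup normalized by $a$ and $b$. By Lemma 8, $b^{-1}a\in P$. Lemma 7 finishes this case.

**Elliptic $g$.** We have $\rho(a)=\rho(b)=\rho(g)/m$; call this number $\rho$. Replace $m$ by a multiple divisible by $|\operatorname{Aut}R|\cdot|\operatorname{Aut}D_4|$. Put $a'=a\,\mathbf e^{-\rho}$ and $b'=b\,\mathbf e^{-\rho}$. Then, for some integer $j$,

$$a'^m=b'^m=gz^{-j}=:g_0\in A .$$

Since $\rho(g_0)=0$, the parabolic subgroup $P=P(g_0)$ is proper. It is normalized by $a$ and $b$, which commute with $g_0$. Let $L$ be its flat, and let $\mathfrak c$ be the $P$-conjugacy class of $g_0$.

By Lemma 9, $a'$ and $b'$ fix points $\tilde x_a$ and $\tilde x_b$ with stabilizer $P$. Their images $x_a,x_b\in L^\circ$ are eigenvectors, with eigenvalue $\zeta=e^\rho$, of the images $w_a,w_b\in\operatorname{Aut}R$ of $a,b$. Both $w_a$ and $w_b$ fix $\mathfrak c$.

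Condition (T) follows from Lemma 10, applied to the restrictions of $\operatorname{res}(a)$ and $\operatorname{res}(b)$ to the $D_4$ factor. Here we use that $\operatorname{res}(z)$ is the full twist of $P$, which is central and invariant under diagram automorphisms. So Proposition 11 gives $n\in N$ fixing $\mathfrak c$, with $nw_an^{-1}=w_b$ on $L$.

The set $\{x\in L^\circ:w_ax=\zeta x\}$ is a complex vector space with finitely many hyperplanes removed, so it is connected. Join $x_a$ to $n^{-1}x_b$ by a path in it. The preimage of $L^\circ$ in $X$ is a covering of $L^\circ$, so we can lift this path starting at $\tilde x_a$. By uniqueness of lifts, its endpoint $\tilde x$ is fixed by $a'$ and has stabilizer $P$.

Choose $\tilde n\in A$ over $n$ with $\tilde n\tilde x=\tilde x_b$. It normalizes $P$ and fixes $\mathfrak c$. After multiplying it by an element of $P$, we may assume that it commutes with $g_0$, and hence with $g$.

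Put $a_1=\tilde na\tilde n^{-1}$. Then $a_1^m=b^m$, and both $a_1\mathbf e^{-\rho}$ and $b\,\mathbf e^{-\rho}$ fix $\tilde x_b$. Hence $b^{-1}a_1\in P$. By Lemma 7, $a_1$ is conjugate to $b$ by an element of $P$. This proves the conjugacy statement.

Finally, suppose that $a$ normalizes no parabolic subgroup other than $1$ and $A$. Then $P=1$ in either case. In the elliptic case $g=z^j$, so $a$ has a central power. In the loxodromic case $a=b$. ∎

As in [GM], it follows that two elements of a spherical Artin group are conjugate if and only if their $m$-th powers are conjugate, for any fixed $m\neq0$.
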